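\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\T{\mathbb T}\def\mS{\mathbb S}
\def\cM{\mathcal M}\def\cE{\mathcal E}
\def\p{\partial}\def\eps{\varepsilon}
\def\div{\operatorname{div}}
\def\fint{{-\!\!\!\!\!\!\int}}

\begin{document}

\title[Stationary Navier--Stokes equations in all dimensions]
{Head pressure estimates and regular solutions of the stationary Navier--Stokes equations in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stationary Navier--Stokes equations
$$-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \div u=0,$$
with a force of arbitrary size. We prove that a regular solution exists in every dimension $d\ge5$: on the torus, on $\R^d$, and in simply connected bounded domains with a slip boundary condition. On the torus and on $\R^d$ this was known for $d\le15$ and bounded forces. Our forces may be unbounded, with any integrability exponent $q>\max\{2,d/3\}$. The main step is an energy estimate for the head pressure, which is a subsolution of an equation with a supercritical divergence-free drift. As a second application, we remove the restriction $d\le16$ from the existence theory of self-similar solutions.

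\medskip
\noindent\textbf{Keywords}: Stationary Navier--Stokes equations, Supercritical drift, Head pressure, Self-similar solutions

\noindent\textbf{AMS 2020 Mathematics Subject Classification:} 35Q30, 35B65, 76D03
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Leray \cite{Le} proved that the stationary Navier--Stokes equations
\begin{equation}\label{NS}
-\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \div u=0
\end{equation}
have a solution with finite Dirichlet integral, however large the force is. Such weak solutions exist in every dimension $d$. They are regular if $d\le3$, and also if $d=4$ by a theorem of Gerhardt \cite{Ge}. This paper is about the existence of regular solutions for $d\ge5$.

The basic quantity is the head pressure $\theta:=\frac12|u|^2+p$. With $\omega_{ij}:=\p_iu_j-\p_ju_i$ and $|\omega|^2:=\sum_{i<j}\omega_{ij}^2$, it satisfies
\begin{equation}\label{head}
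-\Delta\theta+u\cdot\nabla\theta=-|\omega|^2+f\cdot u-\div f.
\end{equation}
Thus $\theta$ is a subsolution of a scalar equation with divergence-free drift $u$.

Equation \eqref{NS} is invariant under the scaling
\begin{equation}\label{scal}
u_\lambda(x)=\lambda u(\lambda x),\qquad p_\lambda(x)=\lambda^2p(\lambda x),\qquad f_\lambda(x)=\lambda^3f(\lambda x),
\end{equation}
for which
$$
\|\nabla u_\lambda\|_2=\lambda^{2-\frac d2}\|\nabla u\|_2,\quad
\|\theta_\lambda\|_m=\lambda^{2-\frac dm}\|\theta\|_m,\quad
\|f_\lambda\|_q=\lambda^{3-\frac dq}\|f\|_q .
$$
The critical exponents for $\theta$ and $f$ are therefore $m=d/2$ and $q=d/3$. A drift with finite Dirichlet integral is
\begin{enumerate}[\rm(i)]
\item subcritical if $d\le3$;
\item critical if $d=4$;
\item supercritical if $d\ge5$.
\end{enumerate}
We describe two problems in the supercritical range.

\subsection{Regular solutions in high dimensions}

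Frehse and R\r{u}\v{z}i\v{c}ka \cite{FR1,FR2} and Struwe \cite{St} discovered that an upper bound for $\theta$ leads to regularity. Struwe constructed regular solutions on $\R^5$. Frehse and R\r{u}\v{z}i\v{c}ka constructed them on the torus for $5\le d\le15$ \cite{FR3,FR4}. They also found solutions of the no-slip problem that are regular in the interior for $d=5,6$ \cite{FR2,FR5}. Li and Yang \cite{LY} treated $\R^d$ for $5\le d\le15$ and bounded, compactly supported forces. To our knowledge, existence for large forces has remained open for $d\ge16$.

The restriction comes from the source $f\cdot u$ in \eqref{head}. To bound $\theta^+$ in $L^m$ with $m>d/2$, one estimates this source in $L^s$ with $s>d/4$. The available bounds for $u$ stop at $s=4$, and so one needs $d<16$.

\subsection{Self-similar solutions}

A solution is self-similar if it is invariant under \eqref{scal}. For $f=0$ and $d\ge4$, \v{S}ver\'ak \cite{Sv} showed that a self-similar solution which is smooth away from the origin vanishes. Bang, Gui, Liu, Wang and Xie \cite{BG} constructed a self-similar solution for every locally Lipschitz $(-3)$-homogeneous force when $4\le d\le16$. In higher dimensions their result requires the force to be a nonnegative multiple of $x$ at each point.

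\subsection{Main results}

Let $D$ be one of the following.
\begin{enumerate}[\rm(a)]
\item The torus $\T_L^d=\R^d/(L\mathbb Z)^d$, where $L\ge1$. Then $f$, $u$ and $p$ have mean zero.
\item A smooth bounded domain whose first de Rham cohomology vanishes, for example a simply connected one. Then $p$ has mean zero, and we impose the Navier--Hodge slip condition
\begin{equation}\label{BC}
u\cdot\nu=0,\qquad \nu_i\omega_{ij}=0\quad\text{on }\p D,
\end{equation}
where $\nu$ is the outer normal.
\item The whole space $\R^d$.
\end{enumerate}
Our assumption on the force is
\begin{enumerate}[\bf(H)]
\item $d\ge5$, $\max\{2,d/3\}<q<\infty$, and $\|f\|_{L^q(D)}+\|f\|_{L^{2d/(d+2)}(D)}\le F$.
\end{enumerate}
We write $\Theta:=(d,q,F)$, and add $D$ to this list in case (b). The period $L$ is not part of $\Theta$.

The key estimate is the following bound for the head pressure.

\begin{theorem}\label{T1}
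Assume {\bf(H)} in case {\rm(a)} or {\rm(b)}, and let $m\in(1,\infty)$ satisfy
\begin{equation}\label{m}
\tfrac1q-\tfrac1d<\tfrac1m<\min\big\{\tfrac2d,\ \tfrac12-\tfrac1d\big\}.
\end{equation}
There are $\kappa=\kappa(\Theta)$ and $C=C(\Theta,m)$ such that every smooth solution of \eqref{NS} satisfies
$$\|(\theta-\kappa)^+\|_{L^m(D)}\le C.$$
\end{theorem}

Condition {\bf(H)} ensures that such an $m$ exists. Theorem \ref{T1} leads to regular solutions in all dimensions.

\begin{theorem}\label{T2}
Assume {\bf(H)}. In each of the cases {\rm(a)}, {\rm(b)}, {\rm(c)}, equation \eqref{NS} has a solution with
\begin{equation}\label{main}
\|\nabla u\|_2+\|u\|_{\frac{2d}{d-2}}
+\sup_{x\in D}\Big(\|u\|_{W^{2,q}(D\cap B_1(x))}+\|\nabla p\|_{L^q(D\cap B_1(x))}\Big)\le C(\Theta).
\end{equation}
If $D=\R^d$ and $f$ is bounded with compact support, there is such a solution with $|u(x)|\le C(1+|x|)^{2-d}$, where $C$ may depend on the solution.
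\end{theorem}

\begin{remark}
Since $q>d/3$, the usual bootstrap shows that these solutions are smooth when $f$ is. For $d\ge6$, condition {\bf(H)} covers the whole subcritical range of $q$.
\end{remark}

\begin{theorem}\label{T3}
Let $d\ge7$, and let $f$ be $(-3)$-homogeneous, measurable and bounded on the unit sphere. Then \eqref{NS} has a self-similar solution on $\R^d\setminus\{0\}$ with $u\in W^{2,q}_{\rm loc}(\R^d\setminus\{0\})$ for all $q<\infty$.
\end{theorem}

With \cite{BG}, this gives existence for locally Lipschitz homogeneous forces in all dimensions $d\ge4$.

The approach is related to the maximum estimate of Chen and Zhang \cite[Theorem 1.4]{CZ} for nonlocal equations with supercritical drifts; see \cite{ZZ} for the Laplacian. In their energy estimate for $(\theta-\kappa)^+$, the drift is handled by integration by parts. The source is then measured against the energy norm of the truncation, and need not lie in a Lebesgue space \cite[Lemma 3.3]{CZ}. The first device is already standard for \eqref{head}. Our treatment of $f\cdot u$ resembles the second.

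More precisely, we regard $|u|^a$, with $a<2$, as a quadratic form on $H^1$. If $\theta^+$ has size $M$, the weighted identity of Frehse, R\r{u}\v{z}i\v{c}ka and Struwe bounds a Morrey norm of $u$ by $M^{1/2}$. The form therefore has norm $O(M^{a/2})$. The resulting inequality for $M$ is sublinear in every dimension, and no $L^s$ bound on $u$ with large $s$ is needed.

The passage from a bound on $\theta^+$ to regularity follows the ideas of \cite{FR1,FR2,St}. We give a full proof, because we need it for unbounded forces and up to the boundary.

\begin{remark}
Theorem \ref{T1} is an a priori estimate. We do not prove that every weak solution is regular, and we do not treat the no-slip condition.
\end{remark}

\subsection{Organization of the paper}

Section 2 collects inequalities and integral identities. Theorem \ref{T1} is proved in Section 3. In Section 4 we use it to control the convection term. Sections 5 and 6 contain the proofs of Theorems \ref{T2} and \ref{T3}.

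We use the following conventions.
\begin{itemize}
\item $X\lesssim Y$ means $X\le CY$, where $C$ depends only on the parameters of the statement being proved. $X\asymp Y$ means $X\lesssim Y\lesssim X$.
\item $a^\pm:=\max\{\pm a,0\}$, $2^*:=2d/(d-2)$, and $\fint$ denotes an average.
\item Repeated indices are summed, and $d\ge5$ throughout.
\end{itemize}

\section{Preliminary}

\subsection{Local inequalities}

In local statements, $\Omega$ is either $\R^d$ or the domain in case (b). Functions on the torus are regarded as periodic functions on $\Omega=\R^d$. Put $\Omega_\rho(x):=\Omega\cap B_\rho(x)$. If $\Omega=\R^d$, let $\ell_0:=1$ and omit all boundary terms. Otherwise $\ell_0\in(0,1]$ is a small number depending only on $\Omega$.

At scales below $\ell_0$, the boundary is a graph with small slope. So for $x\in\bar\Omega$ and $\rho\le\ell_0$, the set $\Omega_\rho(x)$ is star-shaped with respect to a ball of radius $\rho/8$. In particular $|\Omega_\rho(x)|\asymp\rho^d$. If $U$ is a dilate of $\Omega_\rho(x)$ of unit size, the following standard inequalities hold with uniform constants (see \cite[Chapters II and III]{Ga}):
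\begin{gather}
\Big\|v-\fint_Uv\Big\|_{L^1(U)}\lesssim\|\nabla v\|_{L^1(U)},\qquad
\|\nabla v\|_{L^1(U)}\lesssim\|\nabla^2v\|_{L^1(U)}+\|v\|_{L^1(U)},\label{Poi}\\
\|v\|_{L^1(\p U)}\lesssim\|v\|_{W^{1,1}(U)},\qquad
\|v\|_{L^2(U)}\lesssim\|v\|_{L^1(U)}+\|\nabla v\|_{H^{-1}(U)}.\label{Nec}
\end{gather}
The local maximal operator $\cM_\rho v(x):=\sup_{s\le\rho}\fint_{\Omega_s(x)}|v|$ is bounded on $L^t$ for $t>1$. We use it as in Hedberg \cite{He}.

\begin{lemma}
For smooth $v$, $x\in\bar\Omega$ and $\rho\le\ell_0$,
\begin{align}
|v(x)|\le\cM_\rho v(x)&\lesssim\fint_{\Omega_\rho(x)}|v|+\rho\,\cM_\rho(\nabla v)(x),\label{H1}\\
|v(x)|+\rho|\nabla v(x)|&\lesssim\fint_{\Omega_\rho(x)}|v|+\rho^2\cM_\rho(\nabla^2v)(x).\label{H2}
\end{align}
\end{lemma}

\begin{proof}
Let $s/2\le s'\le s\le\rho$. By Poincar\'e's inequality, the means of $|v|$ over $\Omega_s(x)$ and $\Omega_{s'}(x)$ differ by at most $Cs\,\cM_\rho(\nabla v)(x)$. Summing a geometric series gives \eqref{H1}.

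Apply \eqref{H1} to $\nabla v$ and use the second inequality in \eqref{Poi}. This bounds $\rho\,\cM_\rho(\nabla v)(x)$ by the right side of \eqref{H2}. Inserting this bound in \eqref{H1} gives \eqref{H2}.
\end{proof}

The next lemma is the classical form bound for potentials of Kato class (cf. \cite{AS}).

\begin{lemma}\label{Kato}
Let $0<a<2$. Let $V\ge0$ be bounded and measurable on $\R^d$, and suppose that $\int_{B_\rho(y)}V\le N\rho^{d-a}$ for all $y$ and all $\rho\le1$. Then for all $y$ and all $w\in H^1(B_2(y))$,
$$\int_{B_1(y)}Vw^2\le C(d,a)\,N\int_{B_2(y)}\big(|\nabla w|^2+w^2\big).$$
\end{lemma}

\begin{proof}
Let $h$ be the Newtonian potential of $V1_{B_2(y)}$. Since $a<2$, summation over dyadic annuli gives $0\le h\lesssim N$. Put $\psi:=h+N$. For $v\in H^1_0(B_2(y))$,
$$\int\frac{V}{\psi}v^2=\int\nabla\psi\cdot\nabla\frac{v^2}{\psi}
=\int|\nabla v|^2-\int\Big|\nabla v-\frac v\psi\nabla\psi\Big|^2\le\int|\nabla v|^2.$$
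Take $v=\eta w$, with a cutoff $\eta$ equal to $1$ on $B_1(y)$.
\end{proof}

\subsection{Integral identities}

A \emph{solution in} $\Omega_R(x)$ is a triple $(u,p,f)$, smooth on the closure, that satisfies \eqref{NS} there and \eqref{BC} on $\p\Omega\cap B_R(x)$.

\begin{lemma}
Consider a solution in $\Omega_R(x)$, and let $\phi\in C^{1,1}(\bar\Omega)$ be supported in $B_R(x)$. Then
\begin{equation}\label{I1}
\int_\Omega\nabla\theta\cdot(\nabla\phi+\phi u)+\int_\Omega\phi|\omega|^2=\int_\Omega f\cdot(\nabla\phi+\phi u).
\end{equation}
If $\p_\nu\phi=0$ on $\p\Omega$, then
\begin{equation}\label{I2}
-\int_\Omega(u\otimes u+pI):\nabla^2\phi=\int_\Omega f\cdot\nabla\phi .
\end{equation}
If $\phi\ge0$, then, with $C$ depending only on the curvature of $\p\Omega$,
\begin{equation}\label{I3}
\int_\Omega\phi|\nabla u|^2+\frac12\int_\Omega\nabla|u|^2\cdot\nabla\phi
\le\int_\Omega\theta u\cdot\nabla\phi+\int_\Omega\phi f\cdot u+C\int_{\p\Omega}\phi|u|^2 .
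\end{equation}
Identity \eqref{I1} also holds on $D$, for all $\phi\in C^1(\bar D)$, in cases {\rm(a)} and {\rm(b)}.
\end{lemma}

\begin{proof}
Write \eqref{NS} as $-\p_i\omega_{ij}+u_i\omega_{ij}+\p_j\theta=f_j$ and multiply by $\p_j\phi+\phi u_j$. By \eqref{BC} and the antisymmetry of $\omega$, the first term gives $\int(\omega_{ij}\p_i\phi\,u_j+\phi|\omega|^2)$. The second gives $-\int\omega_{ij}\p_i\phi\,u_j$. This proves \eqref{I1}, and density extends it to $C^1$ test functions.

For \eqref{I2}, multiply \eqref{NS} by $\nabla\phi$. The viscous term vanishes as above, and we integrate the other two terms by parts.

For \eqref{I3}, multiply \eqref{NS} by $\phi u$. The only boundary term is $\int_{\p\Omega}\phi\,u\cdot\p_\nu u$. By \eqref{BC},
$u\cdot\p_\nu u=u_j\nu_i\p_ju_i=-u_iu_j\p_j\nu_i$ on $\p\Omega$.
\end{proof}

We obtain test functions with $\p_\nu\phi=0$ by reflection, as in Gr\"uter and Jost \cite{GJ}. For $y$ near $\p\Omega$, let $y^*$ be its reflection along the normal. Fix $x\in\bar\Omega$, and for $y\in\bar\Omega$ put
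$$r:=|y-x|,\qquad r^*:=|y^*-x|.$$
Then $\operatorname{dist}(y,\p\Omega)\le r^*$, and hence $r\le3r^*$. The Jacobian matrix of $y\mapsto y^*$ differs from an orthogonal matrix by $O(\operatorname{dist}(y,\p\Omega))$.

Let $\ell\le\ell_0$, and let $\Phi$ vanish on $[\ell/3,\infty)$, with $\Phi'(s)=sg(s)$ and $g$ Lipschitz. Define
$$\Phi^\sharp(y):=\Phi(r)+\Phi(r^*).$$
The second term is understood to be zero away from $\p\Omega$, and when $\Omega=\R^d$. The function $\Phi^\sharp$ vanishes outside $B_\ell(x)$, and $\p_\nu\Phi^\sharp=0$. For suitable unit vectors $e=e(y)$ and $e^*=e^*(y)$, the chain rule gives
\begin{equation}\label{Hess}
\begin{split}
\nabla^2[\Phi(r)]&=g(r)I+rg'(r)\,e\otimes e,\\
\nabla^2[\Phi(r^*)]&=g(r^*)I+r^*g'(r^*)\,e^*\otimes e^*+O\big(r^*|g(r^*)|+(r^*)^2|g'(r^*)|\big).
\end{split}
\end{equation}
We fix a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\frac16]$ and $\chi=0$ on $[\frac13,\infty)$.

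\subsection{The Stokes system}

We use two standard facts about $-\Delta u+\nabla p=h$, $\div u=0$. Let $1<s<\infty$.

First, there is the interior estimate
\begin{equation}\label{S1}
\|u\|_{W^{2,s}(B_1)}+\|\nabla p\|_{L^s(B_1)}\lesssim\|h\|_{L^s(B_2)}+\|u\|_{L^1(B_2)}.
\end{equation}
Indeed, $u$ minus the Stokes potential of $h1_{B_2}$ is biharmonic, and the Calder\'on--Zygmund theorem applies to the potential.

Second, in cases (a) and (b) the system is uniquely solvable, with $h$ of mean zero in case (a). For each integer $j\ge0$,
\begin{equation}\label{S2}
\|u\|_{W^{j+2,s}(D)}+\|p\|_{W^{j+1,s}(D)}\le C(D,j,s)\|h\|_{W^{j,s}(D)}.
\end{equation}
In case (b), this follows from the Helmholtz decomposition and the $L^s$ theory of the Hodge Laplacian with absolute boundary conditions \cite[Chapter 2]{Sc}. The same reference contains Gaffney's inequality. Under our topological assumption it reads $\|u\|_{H^1(D)}\lesssim\|\omega\|_{L^2(D)}$ for divergence-free $u$ with $u\cdot\nu=0$.

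\section{Upper bound of the head pressure: Proof of Theorem \ref{T1}}

For $x\in\bar\Omega$, define
$$
A(x,\rho):=\rho^{2-d}\int_{\Omega_\rho(x)}\big(|u|^2+|p|\big),\qquad
T(x,\ell):=\int_{\Omega_\ell(x)}\Big(\frac{\theta^+}{r^{d-2}}+\frac{|f|}{r^{d-3}}\Big).
$$
In the interior, the following lemma is a form of the weighted estimate of \cite{FR1,St}. What matters for us is that it is linear in $\theta^+$.

\begin{lemma}\label{Vir}
If $\ell\le\ell_0$, every solution in $\Omega_\ell(x)$ satisfies
\begin{equation}\label{vir}
\sup_{\rho\le\ell}A(x,\rho)+\int_{\Omega_\ell(x)}\frac{|\theta|}{r^{d-2}}\le C(\Omega)\big(A(x,\ell)+T(x,\ell)\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho\le\ell/6$ and $g(s):=\chi(s/\ell)\max\{s,\rho\}^{2-d}$. Use the corresponding $\Phi^\sharp$ in \eqref{I2}. Since $p=\theta-\frac12|u|^2$, for any unit vector $e$ we have
\begin{align*}
Q(s,e)&:=-(u\otimes u+pI):\big(gI+sg'\,e\otimes e\big)\\
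&=\tfrac12\big((d-2)g+sg'\big)|u|^2-sg'\,(u\cdot e)^2-(dg+sg')\,\theta .
\end{align*}
Explicitly,
$$
Q(s,e)=\begin{cases}\rho^{2-d}\big(\frac{d-2}2|u|^2-d\,\theta\big),&s<\rho,\\[2pt]
s^{2-d}\big((d-2)(u\cdot e)^2-2\theta\big),&\rho<s<\ell/6,\end{cases}
$$
and $|Q|\lesssim\ell^{2-d}(|u|^2+|p|)$ for $s\ge\ell/6$.

Write $-\theta=|\theta|-2\theta^+$. We keep the nonnegative terms of $Q(r,e)$ and discard those of $Q(r^*,e^*)$. By \eqref{Hess} and $r\le3r^*$,
\begin{equation}\label{vir2}
\rho^{2-d}\int_{\Omega_\rho(x)}|u|^2+\int_{\Omega_{\ell/6}(x)}\frac{|\theta|}{\max\{r,\rho\}^{d-2}}
\lesssim A(x,\ell)+T(x,\ell)+\mathcal R .
\end{equation}
Here $\mathcal R=0$ if $\Omega=\R^d$, and otherwise
$$\mathcal R=\int_{\Omega_\ell(x)}\frac{|u|^2+|p|}{r^{d-3}}\lesssim\ell\,\sup_{s\le\ell}A(x,s).$$

The left side of \eqref{vir2} dominates $A(x,\rho)$. For $\ell/6\le\rho\le\ell$ we have $A(x,\rho)\lesssim A(x,\ell)$ trivially. The supremum of $A$ is finite by smoothness, so $\mathcal R$ can be absorbed if $\ell_0$ is small. This bounds the first term in \eqref{vir}. Letting $\rho\to0$ in \eqref{vir2} bounds the second.
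\end{proof}

\begin{lemma}\label{En}
Assume {\bf(H)} in case {\rm(a)} or {\rm(b)}. There are $C$ and $\kappa>0$, depending only on $\Theta$, such that every smooth solution satisfies
$$
\|\nabla u\|_2+\|u\|_{2^*}+\sup_xA(x,\ell_0)\le C,\qquad
|\{\theta>\kappa\}|\le\tfrac12\min\{1,|D|\}.
$$
\end{lemma}

\begin{proof}
Taking $\phi=1$ in \eqref{I1} gives $\int|\omega|^2=\int f\cdot u$. The bounds on $u$ follow from Gaffney's and Sobolev's inequalities. On the torus the constants are scale invariant, hence independent of $L$.

On the torus, $p=p_1+p_2$ with $p_1=(-\Delta)^{-1}\p_i\p_j(u_iu_j)$ and $p_2=\Delta^{-1}\div f$. Again uniformly in $L$,
$$\|p_1\|_{d/(d-2)}\lesssim\|u\|_{2^*}^2,\qquad\|p_2\|_2\lesssim\|f\|_{2d/(d+2)}.$$
In case (b), $u\cdot\nabla u$ is bounded in $L^{d/(d-1)}$, so \eqref{S2} bounds $p$ in $L^{d/(d-1)}$. The remaining assertions follow from H\"older's and Chebyshev's inequalities.
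\end{proof}

We now prove the key estimate.

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\kappa$ be as in Lemma \ref{En}. Put
$$
z:=(\theta-\kappa)^+,\quad M:=\|z\|_m,\quad k:=\frac{d-2}d\,m,\quad w:=z^{k/2},\quad\cE:=\int_D|\nabla w|^2 .
$$
We may assume $M\ge1$. By \eqref{m}, $k>2$, and we can choose $b\in(2,k)$ so close to $2$ that
\begin{equation}\label{b}
\frac1q-\frac1m\le\frac2{db}.
\end{equation}
Let $a:=b/(b-1)\in(1,2)$. The set $\{w>0\}$ has measure at most $\frac12\min\{1,|D|\}$. Hence the Sobolev--Poincar\'e inequality gives
\begin{equation}\label{Sob}
\|w\|_2^2\le\|w\|_{2^*}^2=M^k\lesssim\cE .
\end{equation}

{\sc Step 1}. We bound $|u|^a$ as a quadratic form. Since $m>d/2$ and $q>d/3$, H\"older's inequality gives, for $\ell\le\ell_0$,
\begin{equation}\label{Tb}
T(x,\ell)\lesssim\kappa\ell^2+M\ell^{2-d/m}+F\ell^{3-d/q}.
\end{equation}
By Lemmas \ref{Vir} and \ref{En}, $A(x,\rho)\lesssim M$ for all $x\in\bar\Omega$ and $\rho\le\ell_0$. Therefore
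$$\int_{\Omega_\rho(x)}|u|^a\lesssim M^{a/2}\rho^{d-a}.$$
By a covering argument, $V:=|u|^a1_\Omega$ satisfies the hypothesis of Lemma \ref{Kato} with $N=CM^{a/2}$.

In case (a), integrate the conclusion of that lemma over $y$ in a period cell. In case (b), extend $w$ to $H^1(\R^d)$ and integrate over $y\in\R^d$. With \eqref{Sob}, both give
\begin{equation}\label{form}
\int_D|u|^aw^2\lesssim M^{a/2}\,\cE .
\end{equation}

{\sc Step 2}. Take $\phi=z^{k-1}$ in \eqref{I1}. The drift term is $\frac1k\int u\cdot\nabla z^k=0$, and the vorticity term is nonnegative. Hence
$$
(k-1)\int z^{k-2}|\nabla z|^2\le\int|f||u|z^{k-1}+(k-1)\int|f|z^{k-2}|\nabla z| .
$$
By Young's inequality,
\begin{equation}\label{E1}
\cE\lesssim\int|f||u|z^{k-1}+\int|f|^2z^{k-2}.
\end{equation}
Since $k/m=(d-2)/d$, conditions \eqref{m} and \eqref{b} give
$$
\frac2q+\frac{k-2}m\le1,\qquad
\frac1q+\frac1a+\frac{k/b-1}m=1+\frac1q-\frac1m-\frac2{db}\le1 .
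$$
We apply H\"older's inequality on $\{z>0\}$, which has measure at most one. The last integral in \eqref{E1} is at most $F^2M^{k-2}$. For the other one, write $z^{k-1}=w^{2/a}z^{k/b-1}$ and use \eqref{form}:
$$
\int|f||u|z^{k-1}\le F\Big(\int|u|^aw^2\Big)^{1/a}M^{k/b-1}\lesssim\cE^{1/a}M^{k/b-1/2}.
$$
Young's inequality and \eqref{Sob} now yield
$$M^k\lesssim\cE\lesssim M^{k-b/2}+M^{k-2}.$$
Both exponents on the right are smaller than $k$. Thus $M\le C$.
\end{proof}

\section{Decay of the scaled energy}

In this section we fix $x\in\bar\Omega$, $q>d/3$, $\gamma>0$, $K\ge1$ and a solution in $\Omega_{2\ell_0}(x)$. We assume that $\|f\|_{L^q(\Omega_{2\ell_0}(x))}\le K$ and that
\begin{equation}\label{hyp}
A(y,\ell_0)\le K,\quad T(y,\ell)\le K\ell^\gamma\qquad\text{for all }y\in\bar\Omega\cap B_{\ell_0}(x),\ \ell\le\ell_0 .
\end{equation}
Constants depend only on $d,q,\gamma,K$ and $\Omega$. For the same points $y$, Lemma \ref{Vir} gives
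\begin{equation}\label{Mor}
\sup_{\rho\le\ell_0}A(y,\rho)\lesssim1,\qquad\int_{\Omega_{\ell_0}(x)}\frac{|\theta|}{r^{d-2}}\lesssim1 .
\end{equation}

\begin{lemma}\label{L4}
For $R\le\ell_0/2$,
$$
R^{4-d}\int_{\Omega_R(x)}\big(|\nabla u|^2+|u|^4+\theta^2\big)+R^{3-d}\int_{\p\Omega\cap B_R(x)}|u|^2\lesssim1 .
$$
\end{lemma}

\begin{proof}
Translate $x$ to the origin and apply \eqref{scal} with $\lambda=R$. This preserves the bounds \eqref{Mor}, and increases neither $\|f\|_q$ nor the curvature of the boundary. Let $U_s$ be the image of $\Omega_{sR}(x)$, and put $E(s):=\|\nabla u\|_{L^2(U_s)}$. Fix $1\le s<t\le2$, and let $h:=(t-s)/2$ and $s':=s+h$.

For $y\in U_{s'}$, put $G(y):=\cM_h(\nabla u)(y)$. By \eqref{H1} and \eqref{Mor},
$$|u(y)|\lesssim\rho^{-1}+\rho\,G(y)\qquad\text{for }\rho\le h.$$
The choice $\rho=\min\{h,G(y)^{-1/2}\}$ gives $|u|^2\lesssim G+h^{-2}$. Hence
$$\|u\|_{L^4(U_{s'})}^2\lesssim E(t)+h^{-2}.$$
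We have $\nabla p=\Delta u-\div(u\otimes u)+f$, and $L^q\subset H^{-1}$ because $q>2d/(d+2)$. So \eqref{Nec}, applied to $|u|^2$ and to $p$, yields
\begin{equation}\label{aux}
\|u\|_{L^4(U_{s'})}^2+\|\theta\|_{L^2(U_{s'})}+\|u\|_{L^2(\p U_{s'})}^2\lesssim E(t)+h^{-2}.
\end{equation}

Now use \eqref{I3} with a cutoff supported in $B_{s'}$ and equal to $1$ on $B_s$. Since $\|u\|_{L^2(U_2)}+\|f\|_{L^{4/3}(U_2)}\lesssim1$, we get
$$E(s)^2\le Ch^{-1}\big(E(t)+h^{-2}\big)\le\tfrac12E(t)^2+C'h^{-3}.$$
The standard iteration lemma \cite[Chapter V, Lemma 3.1]{Gi} gives $E(3/2)\lesssim1$. Estimate \eqref{aux} with $s=1$ and $t=3/2$ finishes the proof.
\end{proof}

\begin{proposition}\label{Conv}
For $\rho\le\ell_0/2$ we have $A(x,\rho)\lesssim|\log\rho|^{-1/2}$. Moreover, for every $\eps>0$ there is $C_\eps=C(\eps,d,q,\gamma,K,\Omega)$ such that
\begin{equation}\label{conv}
|u(x)|\,|\nabla u(x)|\le\eps\,\cM_{\ell_0}(\nabla^2u)(x)+C_\eps .
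\end{equation}
\end{proposition}

\begin{proof}
{\sc Step 1}. Let $\ell:=\ell_0/2$, $\rho_j:=2^{-j}\ell$ and $\Omega^j:=\Omega_{\rho_j}(x)$. Fix an integer $N\ge2$. For $\beta>0$ and $r<\ell$,
\begin{equation}\label{dy}
(r+\rho_N)^{-\beta}\asymp\sum_{j=0}^N\rho_j^{-\beta}1_{\{r<\rho_j\}} .
\end{equation}
Put $\vartheta_j:=\rho_j^{2-d}\int_{\Omega^j}|\theta|$. By \eqref{Mor} and \eqref{dy}, $\sum_j\vartheta_j\lesssim1$.

Let $\phi:=\Phi^\sharp$ with $\Phi(s):=\chi(s/\ell)(s^2+\rho_N^2)^{(4-d)/2}$. A direct computation gives
$$
-\Delta(r^2+\rho_N^2)^{\frac{4-d}2}=(d-4)\frac{2r^2+d\rho_N^2}{(r^2+\rho_N^2)^{d/2}} .
$$
By \eqref{Hess} and $r\le3r^*$, we therefore have on $\Omega_\ell(x)$
\begin{gather*}
0\le\phi\lesssim(r+\rho_N)^{4-d},\qquad|\nabla\phi|\lesssim(r+\rho_N)^{3-d},\\
-\Delta\phi\ge c\,(r+\rho_N)^{2-d}-C(r+\rho_N)^{3-d},
\end{gather*}
with $c>0$. Since $\p_\nu\phi=0$, we have $\int\nabla|u|^2\cdot\nabla\phi=-\int|u|^2\Delta\phi$. Hence \eqref{I3} and \eqref{dy} imply
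\begin{align*}
\sum_{j=0}^N\rho_j^{2-d}\int_{\Omega^j}|u|^2\lesssim\sum_{j=0}^N\Big(&\rho_j^{3-d}\int_{\Omega^j}\big(|\theta||u|+|u|^2\big)
+\rho_j^{4-d}\int_{\Omega^j}|f||u|\\
&+\rho_j^{4-d}\int_{\p\Omega\cap B_{\rho_j}(x)}|u|^2\Big).
\end{align*}
By H\"older's inequality,
$$\int|\theta||u|\le\|\theta\|_1^{1/2}\|\theta\|_2^{1/2}\|u\|_4,\qquad\int|f||u|\le\|f\|_{4/3}\|u\|_4.$$
So Lemma \ref{L4} shows that the $j$-th term on the right is $O(\vartheta_j^{1/2}+\rho_j+\rho_j^{3-d/q})$. Since $|p|\le|\theta|+\frac12|u|^2$, we obtain
$$\sum_{j=0}^NA(x,\rho_j)\lesssim1+\sum_{j=0}^N\vartheta_j^{1/2}\lesssim N^{1/2}.$$
Thus $A(x,\rho_j)\lesssim N^{-1/2}$ for some $j\in[N/2,N]$. Lemma \ref{Vir} at the scale $\rho_j$, together with \eqref{hyp}, gives
$$A(x,\rho)\lesssim N^{-1/2}+2^{-\gamma N/2}\qquad\text{for all }\rho\le\rho_N .$$
With \eqref{Mor}, this proves the first assertion.

{\sc Step 2}. Let $\delta>0$. By Step 1 there is $\rho_\delta\le\ell_0$, depending only on $\delta$ and the parameters, such that $\fint_{\Omega_\rho(x)}|u|\le\delta/\rho$ for $\rho\le\rho_\delta$. Put
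$$H:=\cM_{\ell_0}(\nabla^2u)(x),\qquad\rho:=\min\{\rho_\delta,(\delta/H)^{1/3}\}.$$
Then $\rho^2H\le\delta/\rho$, so \eqref{H2} gives $|u(x)|+\rho|\nabla u(x)|\lesssim\delta/\rho$. Consequently
$$|u(x)|\,|\nabla u(x)|\lesssim\delta^2\rho^{-3}\le\delta H+\delta^2\rho_\delta^{-3}.$$
Choosing $\delta$ small gives \eqref{conv}.
\end{proof}

\section{Existence of regular solutions: Proof of Theorem \ref{T2}}

\begin{lemma}\label{Apr}
Assume {\bf(H)} in case {\rm(a)} or {\rm(b)}. Then every smooth solution satisfies \eqref{main}.
\end{lemma}

\begin{proof}
Lemma \ref{En} bounds the first two terms of \eqref{main}. By that lemma, Theorem \ref{T1} and \eqref{Tb}, condition \eqref{hyp} holds at every point, with $K$ and $\gamma$ depending only on $\Theta$. So \eqref{conv} holds everywhere.

In case (b), \eqref{S2} and the maximal theorem give
$$\|u\|_{W^{2,q}}+\|\nabla p\|_q\lesssim\|f\|_q+\|u\cdot\nabla u\|_q\lesssim\eps\|\nabla^2u\|_q+C_\eps+1 .$$
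In case (a), let $S$ be the supremum in \eqref{main}, which is finite. By \eqref{S1} and the maximal theorem,
$$S\lesssim1+\sup_x\|u\cdot\nabla u\|_{L^q(B_2(x))}\lesssim\eps\sup_x\|\nabla^2u\|_{L^q(B_3(x))}+C_\eps+1\lesssim\eps S+C_\eps+1.$$
In both cases, take $\eps$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
{\sc Step 1}. Consider case (a) or (b), first with smooth $f$. Let $X$ be the Banach space of divergence-free $C^1$ fields that have mean zero in case (a) and are tangent to $\p D$ in case (b). For $t\in[0,1]$ and $u\in X$, let $\mathcal T_t(u)$ solve the Stokes system with right side $tf-u\cdot\nabla u$.

By \eqref{S2} with $s>d$, the map $\mathcal T:[0,1]\times X\to X$ is continuous and compact, and its fixed points are smooth. Lemma \ref{Apr}, used with an exponent $q>d$, bounds all fixed points in $X$. By the energy identity, the only fixed point of $\mathcal T_0$ is $0$. Its index is one, because $\|\mathcal T_0(u)\|_X\lesssim\|u\|_X^2$. By the homotopy invariance of the Leray--Schauder degree, $\mathcal T_1$ has a fixed point.

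For general $f$, approximate by smooth forces in $L^q(D)$. Lemma \ref{Apr} gives uniform bounds. Along a subsequence the velocities converge weakly in $W^{2,q}$ and strongly in $W^{1,q}\subset H^1$. The limit is a solution satisfying \eqref{main}.

{\sc Step 2}. Let $D=\R^d$. Choose $f_j\in C_c^\infty(\R^d)$ converging to $f$ in $L^q\cap L^{2d/(d+2)}$. Choose $L_j\to\infty$ such that $f_j$ is supported in $(-L_j/2,L_j/2)^d$. Regard $f_j$ as a function on $\T^d_{L_j}$ and subtract its mean. These means tend to zero, and the subtraction at most doubles each Lebesgue norm.

Step 1 gives solutions $(u_j,p_j)$ satisfying \eqref{main} uniformly in $j$. The pressures are bounded in $L^1_{\rm loc}$ by Lemma \ref{En}. A subsequence converges on every ball, as in Step 1, to a solution on $\R^d$ satisfying \eqref{main}.

{\sc Step 3}. Suppose that $f$ is bounded with compact support, and take $q>d$. Then $u\in L^{2^*}\cap L^\infty$. Let $\Gamma$ be the fundamental solution of the Stokes system, so that $|\Gamma|\lesssim|x|^{2-d}$ and $|\nabla\Gamma|\lesssim|x|^{1-d}$. Then
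$$u=\Gamma*f-\nabla\Gamma*(u\otimes u),$$
because the difference of the two sides is biharmonic and lies in $L^{2^*}+L^{d/(d-3)}$. With $\psi(x):=(1+|x|)^{2-d}$, it follows that for each $R\ge1$,
$$
|u|\le C_R\psi+\mathcal K|u|,\qquad
\mathcal Kh(x):=C\int_{|y|>R}\frac{|u(y)|\,h(y)}{|x-y|^{d-1}}\,dy .
$$

Since $u\in L^{d-1}\cap L^{d+1}$, we have $\eps_R:=\|\mathcal K1\|_\infty\to0$ as $R\to\infty$. If $|y|\ge|x|/2$, then $\psi(y)\lesssim\psi(x)$. If $R<|y|<|x|/2$, then $|x-y|^{1-d}\psi(y)\lesssim\psi(x)|y|^{1-d}$. Hence $\mathcal K\psi\lesssim\eps_R\psi$. For large $R$ we thus have $\mathcal K1\le\frac12$ and $\mathcal K\psi\le\frac12\psi$. Iterating the inequality for $|u|$ gives $|u|\le2C_R\psi$.
\end{proof}

\section{Self-similar solutions: Proof of Theorem \ref{T3}}

In this section $d\ge7$, $\Omega=\R^d$ and $\mS:=\p B_1$. Integrals and norms without an indicated domain are taken over $\mS$, and derivatives are those of $\R^d$. If a locally Lipschitz vector field $W$ on $\R^d\setminus\{0\}$ is homogeneous of degree $\mu$, the divergence theorem on annuli gives
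\begin{equation}\label{hom}
\int\div W=(d-1+\mu)\int W\cdot x .
\end{equation}

The use of the radial velocity and the exponent $k$ below come from \cite{Sv,BG}. The new ingredient is again Lemma \ref{Kato}.

\begin{lemma}\label{SS}
Let $(u,p,f)$ be a self-similar solution that is smooth away from the origin, with $\|f\|_\infty\le F$. Then for every $q\in(d,\infty)$,
$$\|u\|_{W^{2,q}(\{7<|x|<9\})}\le C(d,q,F).$$
If $f=0$, then $u=0$.
\end{lemma}

\begin{proof}
Put
$$
k:=\frac{d-2}2>2,\quad m:=\frac{d-1}{d-3}\,k,\quad w:=(\theta^+)^{k/2},\quad M:=\|\theta^+\|_m,\quad\cE:=\int|\nabla w|^2 .
$$
Note that $m>(d-1)/2>2$.

{\sc Step 1}. We bound the kinetic energy in terms of $M$. Let $\xi:=x\cdot u$, which is homogeneous of degree $0$. Multiply \eqref{NS} by $x$ and use $x\cdot\nabla p=-2p$ to get
$$-\Delta\xi+u\cdot\nabla\xi=2\theta+x\cdot f .$$
Integrate this equation against $1$ and against $\xi^+$. By \eqref{hom},
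\begin{gather}
(d-2)\int\xi^2=2\int\theta+\int x\cdot f,\label{x1}\\
0\le\int|\nabla\xi^+|^2+\frac{d-2}2\int(\xi^+)^3=2\int\theta\xi^++\int(x\cdot f)\,\xi^+ .\label{x2}
\end{gather}
Next, integrate the identity $-\frac12\Delta|u|^2+|\nabla u|^2+\div(\theta u)=f\cdot u$. By \eqref{hom},
\begin{equation}\label{x3}
\int|\nabla u|^2+(d-4)\int|u|^2=-(d-4)\int\theta\xi+\int f\cdot u .
\end{equation}
From \eqref{x1} we obtain $\|\xi\|_2^2+\|\theta\|_1\lesssim1+M$. From \eqref{x2},
$$-\int\theta\xi\le\frac F2\int\xi^++\int\theta^+\xi^-\lesssim(1+M)^{3/2}.$$
Hence \eqref{x3} gives
\begin{equation}\label{x4}
\int\big(|u|^2+|p|\big)\lesssim(1+M)^{3/2}.
\end{equation}

{\sc Step 2}. Let $4\le|y|\le12$ and $\rho\le1$. In polar coordinates, H\"older's inequality on $\mS$ gives
$$\int_{B_\rho(y)}\theta^+\lesssim M\rho^{d-2+\gamma},\qquad\gamma:=2-\frac{d-1}m>0 .$$
Together with \eqref{x4}, this yields
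\begin{equation}\label{x5}
A(y,1)\lesssim(1+M)^{3/2},\qquad T(y,\ell)\lesssim M\ell^\gamma+\ell^3\quad\text{for }\ell\le1 .
\end{equation}
By Lemma \ref{Vir}, $\int_{B_\rho(y)}|u|\lesssim(1+M)^{3/4}\rho^{d-1}$. Apply Lemma \ref{Kato} with $a=1$ and $V=|u|1_{\{6<|x|<10\}}$, on balls centered on $\p B_8$.

Since $x\cdot\nabla w=-kw$, we have $\|w\|_{H^1(\mS)}^2\lesssim\cE$. By homogeneity and Sobolev's inequality on $\mS$, we conclude that
\begin{equation}\label{x6}
\int|u|w^2\lesssim(1+M)^{3/4}\,\cE,\qquad M^k\lesssim\cE .
\end{equation}

{\sc Step 3}. Multiply \eqref{head} by $(\theta^+)^{k-1}$ and integrate over $\mS$. The three fields $(\theta^+)^{k-1}\nabla\theta$, $(\theta^+)^ku$ and $(\theta^+)^{k-1}f$ are homogeneous of degree $1-d$. By \eqref{hom}, their divergences have integral zero. As in \eqref{E1}, we get
\begin{equation}\label{x7}
\cE\lesssim\int|f||u|(\theta^+)^{k-1}+\int|f|^2(\theta^+)^{k-2}.
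\end{equation}
By H\"older's inequality, \eqref{x4} and \eqref{x6},
$$
\int|u|(\theta^+)^{k-1}\le\Big(\int|u|w^2\Big)^{1-1/k}\Big(\int|u|\Big)^{1/k}\lesssim(1+M)^{3/4}\,\cE^{1-1/k}.
$$
Young's inequality gives $M^k\lesssim\cE\lesssim(1+M)^{3k/4}+M^{k-2}$. Thus $M\le C$.

By \eqref{x5}, Proposition \ref{Conv} now applies at every point with $6\le|x|\le10$. By homogeneity, the $L^q$ norms of $\nabla^2u$ on any two fixed annuli are comparable. The absorption argument of Lemma \ref{Apr}, based on \eqref{S1}, therefore gives the asserted bound.

If $f=0$, then \eqref{x7} gives $\theta^+=0$. Then \eqref{x1} gives $\xi=0$, and \eqref{x3} gives $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
First let $f$ be smooth away from the origin. Let $X$ be the Banach space of $(-1)$-homogeneous divergence-free fields of class $C^1$ on $\R^d\setminus\{0\}$, normed by $C^1(\mS)$. Define
$$\mathcal T_t(u):=\Gamma*(tf-u\cdot\nabla u),\qquad t\in[0,1].$$
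The right-hand factor is $(-3)$-homogeneous and bounded on $\mS$. So this convolution, and the corresponding one for the pressure, converge absolutely away from the origin. They are homogeneous of degrees $-1$ and $-2$.

By \eqref{S1}, $\mathcal T$ is continuous and compact, and its fixed points are smooth away from the origin. Lemma \ref{SS} bounds the fixed points in $X$ and shows that $0$ is the only fixed point of $\mathcal T_0$. The degree argument of Section 5 gives a fixed point of $\mathcal T_1$.

For general $f$, choose smooth homogeneous forces that converge to $f$ almost everywhere and are uniformly bounded on $\mS$. By Lemma \ref{SS}, the corresponding velocities are bounded in $W^{2,q}_{\rm loc}(\R^d\setminus\{0\})$ for every $q<\infty$. The pressures are bounded in $L^1(\mS)$ by \eqref{x4}. Passing to the limit along a subsequence gives the required solution.
\end{proof}

\end{document}
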